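# Degenerations of the Hitchin system for all reductive groups and all stable curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every connected reductive group $G$, we extend the moduli space of semistable $G$-Higgs bundles over the moduli stack of stable pointed curves, with a projective Hitchin map. The limits are principal Higgs bundles on certain toric Artin-stack curves. The moduli stack is smooth with normal crossing boundary when the twisting line bundle is more positive than $\omega$. For the logarithmic canonical twist, the Hitchin map is flat.

## 1. Introduction

### Previous results

Balaji, Barik and Nagaraj [BBN] degenerate the moduli space of $L$-twisted Hitchin pairs for $GL_n$. They assume coprime rank and degree, a single node, and $\deg L>\deg\omega$. Their model is regular, with normal crossing special fibre and proper Hitchin map. The strongest related results I know are the following.

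* For $GL_n$, Ben-Bassat, Das and Pantev [BDP] treat stacks of Higgs bundles over stable curves. Donagi and Fernandez Herrero [DF] construct moduli spaces over $\overline{\mathcal M}_{g,k}$, in every rank and degree, with flat proper Hitchin map for $L=\omega^{\log}$. They list other reductive groups as an open direction, noting that there is no good notion of Gieseker $G$-bundle.
* For simple, simply connected $G$, one node and no Higgs field, Solis [So] constructs a complete degeneration of the stack of bundles. For an irreducible special fibre, Balaji [Ba] obtains a regular stack and a proper flat degeneration of the moduli space.
* For semisimple $G$, Muñoz Castañeda and Schmitt [Mu, MS] compactify the moduli of bundles over $\overline M_g$ using singular principal bundles. To my knowledge, flatness is not known for these spaces in general.
* Halpern-Leistner, Fernandez Herrero, Inchiostro and Stephens [HFIS] announce a proper moduli space of $SL_n$-bundles on stacky semistable curves.

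### The new result

We work over $\mathbb C$. Let $G$ be connected reductive of rank $r$, and let $d\in\pi_1(G)$. Let $S$ be a connected smooth Deligne–Mumford stack of finite type. Let $C\to S$ be a flat family of connected projective nodal curves of genus $g$, with a relatively very ample $\mathcal O(1)$.

Assume that, étale locally on $S$, the nodes $e$ of each fibre have equations $xy=s_e$, with the $s_e$ part of a coordinate system. Examples are the universal curve over $\overline{\mathcal M}_{g,k}$ and the regular one-node families of [BBN]. Let $S^\circ$ be the locus of smooth fibres.

Let $L$ be any line bundle on $C$. The Hitchin base $A\to S$ parametrizes sections of $\bigoplus L^{d_i}$, where the $d_i$ are the degrees of the basic invariants of $\mathfrak g$. A Higgs bundle is a $G$-bundle $P$ with a section $\phi$ of $\operatorname{ad}P\otimes L$.

**Theorem.** There is a smooth stack $\mathfrak E$, flat over $S$, and a flat family $\mathcal C\to\mathfrak E$ of stacky curves with good moduli space $C_{\mathfrak E}$. The stack of Higgs bundles on its fibres has an open substack $\mathcal M$ with the following properties.

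1. Over $S^\circ$, $\mathcal M$ is the stack of semistable $G$-Higgs bundles of type $d$ on the fibres of $C$.
2. $\mathcal M$ has a good moduli space $M$ relative to $S$, and the Hitchin map $M\to A$ is projective.
3. Suppose that, on every fibre, $L\otimes\omega^{-1}$ has positive total degree and nonnegative degree on each component. Then $\mathcal M$ is smooth over $\mathbb C$ with normal crossing boundary, and $\mathcal M$ and $M$ are flat over $S$. For a fixed integer $N$, the map $\mathcal M\to S$ is smooth-locally a product of maps $s_e=(t_{e,0}\cdots t_{e,r})^N$ with a smooth map.
4. Suppose that $(C,D)$ is a family of stable pointed curves and $L=\omega(D)$, where $D=0$ is allowed. Then $\mathcal M$ is a local complete intersection, and $\mathcal M$ and $M$ are flat over $A$ and over $S$.
5. The locus $\phi=0$ always satisfies the conclusions of (3). Its good moduli space is a flat projective extension over $S$ of the moduli space of semistable $G$-bundles.

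**Corollary.** Let $S$ be a smooth curve with a parameter $s$, and let $C$ have just one singular fibre, at $s=0$, irreducible with one node. Assume $\deg L>\deg\omega$. After extracting an $N$-th root of $s$, the stack of semistable $G$-Higgs bundles of type $d$ has a regular model with reduced normal crossing special fibre, whose good moduli space is projective over the Hitchin base.

Thus the degeneration and properness theorems of [BBN] extend to every group, degree and stable curve. Parts (2) and (4) extend [DF, Theorem A(1)] to every reductive group.

Regularity is asserted for the stack, since $M$ is usually singular even over $S^\circ$. The model depends on auxiliary choices, and I do not claim that it equals Gieseker's model for $GL_n$.

**Sources of ideas.** Describing local types by simplices in the apartment follows [MT, So, Ba]. The curves $\mathcal C$ are instances of Satriano's canonical stacks [Sa]. Using instability flags to control a limiting $G$-structure follows [RR, MS], and the two-step quotient follows [NS]. Section 7 adapts Ginzburg's argument [Gi].

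All constructions commute with étale base change on $S$, so in the proofs we take $S$ to be a scheme. We write $C^{sm}$ for the complement of the nodes.

## 2. Cox curves and admissible bundles

### 2.1. A coloured triangulation

Fix a maximal torus $T$, with cocharacter lattice $Y$ and Weyl group $W$. Put $\widetilde W=Y\rtimes W$.

Fix a faithful representation $V=\bigoplus V_j$, with each $V_j$ irreducible, such that $\det V$ is trivial and every simple ideal of $\mathfrak g$ is among the $V_j$. Put $n=\dim V$ and $n_j=\dim V_j$. A *weight* means a weight of $V$, counted with multiplicity. In particular, roots are weights.

The hyperplanes $\chi=k$, for nonzero weights $\chi$ and $k\in\mathbb Z$, cut $Y_{\mathbb R}$ into bounded polytopes, called *cells*. Let $\Sigma$ be the barycentric subdivision. Give the barycentre of an $i$-dimensional cell the *colour* $i$.

The group $\widetilde W$ preserves colours and has finitely many orbits on $\Sigma$. The vertices of a simplex have distinct colours. So an element fixing an interior point of a simplex fixes that simplex pointwise.

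Choose $N>0$ with $Nv\in Y$ for all vertices $v$. Choose integers $0=w_0\ll w_1\ll\dots\ll w_r$ such that the piecewise affine function with value $-w_i$ at vertices of colour $i$ is strictly convex on the subdivision of each cell. This is possible because $\Sigma$ arises by star subdivisions in order of decreasing dimension.

### 2.2. The curves

Put $H=\{\lambda\in\mathbb G_m^{r+1}:\prod\lambda_i^N=1\}$.

For each local boundary branch $s_e=0$, consider the stack of $r+1$ line bundles with sections $t_{e,i}$, together with an identification of the $N$-th power of their product with that divisor. It is the pullback of
$$[\mathbb A^{r+1}/H]\to\mathbb A^1,\qquad s=(t_0\cdots t_r)^N .$$
The fibre products over all branches glue to a smooth stack $\mathfrak E$, flat over $S$ and equal to $S$ over $S^\circ$. Let $\Delta_i$ be the divisor $\prod_e t_{e,i}=0$, and put
$$\mathcal N=\mathcal O\Big(-\sum w_i\Delta_i\Big).$$

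Over a smooth chart of $\mathfrak E$, the pullback of $C$ is toroidal, with local equation $xy=\prod t_i^N$. By [Sa, §3], the Cox quotient presentations of the toric charts of a toroidal scheme glue canonically to a smooth stack having that scheme as good moduli space. The construction commutes with smooth base change. We obtain the *Cox curve* $p:\mathcal C\to C_{\mathfrak E}$.

Over a ring $B$, its local form at a node is $[\operatorname{Spec}\Lambda/H]$, where
$$\Lambda=B[x_0,y_0,\dots,x_r,y_r]/(x_iy_i-t_i),\qquad x=\prod x_i^N,\quad y=\prod y_i^N .$$
The group $H$ scales $x_i$ by $\lambda_i$ and $y_i$ by $\lambda_i^{-1}$. The ring $\Lambda$ is $B$-free, $\Lambda^H=B[x,y]/(xy-s)$, and $p$ is an isomorphism over $C^{sm}$.

Near a node, let $J$ be the nonempty set of $i$ for which $t_i$ vanishes. We may normalize $t_i=x_i=y_i=1$ for $i\notin J$. This leaves the same model with index set $J$ and group $H_J$, of dimension $|J|-1$.

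### 2.3. The bundles

For a simplex $\tau\in\Sigma$ with vertices $v_i$ of colours $i\in J$, define
$$\rho_\tau:H_J\to T,\qquad \lambda\mapsto\prod\lambda_i^{Nv_i}.$$
Let $P_\tau$ be the induced $G$-bundle on the local model. Up to isomorphism, it depends only on the $\widetilde W$-orbit of $\tau$.

Call a $G$-bundle on a family of Cox curves *admissible* if, at every node, the stabilizer $H_J$ of the origin acts on it through a conjugate of some $\rho_\tau$.

**Lemma 1.** An admissible bundle is isomorphic to $P_\tau$ over an étale neighbourhood of the node in $C$. Admissibility is an open condition.

*Proof.* The scheme $\operatorname{Isom}(P_\tau,P)$ is smooth, affine and $H_J$-equivariant over the local chart. It has a fixed point over the origin. Eigenfunctions cut out an invariant slice through this point that is étale there over the chart. By Luna's fundamental lemma, the slice is locally pulled back from an étale neighbourhood of the node. At nearby nodes, the types of $P_\tau$ are faces of $\tau$, which gives openness. ∎

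For a flat family of stacks with affine diagonal and projective good moduli space, the stack of $G$-bundles is algebraic, locally of finite type, with affine diagonal [HP, §§4–5]. For $\mathcal C$ it is smooth over $\mathfrak E$, because $p_*$ is exact and so $H^2(\operatorname{ad}P)=0$.

Each connected component of the admissible locus therefore has a dense irreducible open part over $S^\circ$, and hence a topological type. Let $\mathcal B$ be the union of the components of type $d$. Let $\mathcal H\to\mathcal B$ be the affine morphism parametrizing Higgs fields. Put
$$E_j=p_*V_j(P),\qquad E=\bigoplus E_j,\qquad \mathfrak g_P=p_*\operatorname{ad}P .$$

**Lemma 2.** These sheaves are flat over the base, commute with base change, and have torsion-free fibres. On each fibre, the trace form of $V$ identifies $\mathfrak g_P$ with its dual.

*Proof.* Write $z_i^k=x_i^k$ for $k\ge0$ and $z_i^k=y_i^{-k}$ for $k<0$. Locally, the sheaves are sums of $H_J$-eigenspaces $I_\chi\subset\Lambda$, where $\chi$ is a weight or zero. The module $I_\chi$ has $B$-basis
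$$e_\ell=\prod z_i^{N\ell(v_i)},\qquad \ell\in\chi+\mathbb Z.$$
This gives flatness and base change.

Choose $\ell$ with $0\le\ell\le1$ on $\tau$, and write $t^\ell=\prod t_i^{N\ell(v_i)}$. Then $I_\chi$ has generators $e_\ell,e_{\ell-1}$ and relations
$$y\,e_\ell=t^\ell e_{\ell-1},\qquad x\,e_{\ell-1}=t^{1-\ell}e_\ell .\tag{1}$$

Let $\alpha$ be an interior point of $\tau$, and pass to the fibre. If $\chi(\alpha)\in\mathbb Z$, then $I_\chi$ is free of rank one. Otherwise it is isomorphic to the normalization $\widetilde{\mathcal O}$.

In the first case, the pairing with $I_{-\chi}$ is clearly perfect. In the second, $e_\ell e_{1-\ell}=x$ and $e_{\ell-1}e_{-\ell}=y$. These identify $I_{-\chi}$ with $(x,y)=\operatorname{Hom}(\widetilde{\mathcal O},\mathcal O)$. ∎

## 3. Local theory

The functions $\prod x_i^{Nv_i}$ and $\prod y_i^{-Nv_i}$ trivialize $P_\tau$ on $x\ne0$ and $y\neq0$ respectively. Their ratio is $\prod t_i^{Nv_i}$.

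Over an algebraically closed field $\Bbbk$, they embed the formal automorphism group of $P_\tau$ in $G(\Bbbk((x)))\times G(\Bbbk((y)))$. For $\alpha$ interior to $\tau$, let $\mathcal P_\alpha$ and $\mathcal P_{-\alpha}$ be the parahoric subgroups of the two factors. Let $Z_\tau$ be the group generated by $T$ and the root groups with $a(\alpha)\in\mathbb Z$.

**Lemma 3.** The formal automorphism group contains the product of the pro-unipotent radicals of $\mathcal P_\alpha$ and $\mathcal P_{-\alpha}$. It also contains $Z_\tau$, which projects isomorphically onto a Levi factor of each.

*Proof.* The group contains $T(\widehat{\mathcal O})$ and the root groups $\exp(I_a)$. If $a(\alpha)\notin\mathbb Z$, then
$$I_a=x^{\lceil -a(\alpha)\rceil}\Bbbk[[x]]\oplus y^{\lceil a(\alpha)\rceil}\Bbbk[[y]].$$
If $a(\alpha)\in\mathbb Z$, then $I_a$ is the submodule of this sum where the leading coefficients agree. Both claims follow from the root group descriptions of parahorics. ∎

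We use formal gluing of bundles along the nodes [St, Tag 05E5], applied equivariantly to $\Lambda$.

For example, let $P$ be admissible on a fibre. Choose formal isomorphisms $P\cong P_\tau$ at the nodes, taking $\tau$ from a fixed finite set of orbit representatives. The branch trivializations extend $P|_{C^{sm}}$ to a bundle $\widetilde P$ on the normalization. By (1), **$E$ and the pushforward of $V(\widetilde P)$ differ by poles of uniformly bounded order at the nodes.** The same holds for $\mathfrak g_P$ and $\operatorname{ad}\widetilde P$.

**Lemma 4.** Let $R=\Bbbk[[\pi]]$, and let $\operatorname{Spec}R\to S$ send the generic point into $S^\circ$. Consider pairs consisting of a lift to $\mathfrak E$ and an admissible bundle. Restriction from such pairs to $G$-bundles on $C_R^{sm}$ is fully faithful. Every $G$-bundle on $C_R^{sm}$ is in its essential image after a finite extension of $R$.

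*Proof.* By formal gluing, we may work at one node $xy=\pi^b$. This is the quotient of $X=\operatorname{Spec}\Bbbk[[u,u']]$ by $\mu_b$, with $x=u^b$, $y=u'^b$ and $\pi=uu'$.

A $G$-bundle on the punctured quotient extends equivariantly over the regular surface $X$. It is therefore induced by a homomorphism $\mu_b\to G$. Up to conjugacy, this is the restriction of some $\eta\in Y$. The bundle is classified by the $\widetilde W$-orbit of $\alpha=\eta/b$, which is unchanged by ramified extension of $R$.

Lifts to $\mathfrak E$ have no nontrivial automorphisms and are represented uniquely by $t_i=\pi^{b_i}$ with $N\sum b_i=b$. Pull $P_\tau$ back to $X$ along $x_i=u^{b_i}$, $y_i=u'^{b_i}$. Its invariant is
$$\alpha=\sum (Nb_i/b)\,v_i .$$
After ramification, every rational $\alpha$ has this form. This proves existence. Since colours are $\widetilde W$-invariant, the orbit of $\alpha$ determines the $b_i$ and the orbit of $\tau$.

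It remains to extend an automorphism of $P_\tau$ from the punctured surface to the Cox curve. Such an extension is unique by flatness over $R$. The automorphism is an equivariant map $\gamma:X\to G$.

The element $\gamma(0)$ centralizes $\eta(\mu_b)$. That centralizer is generated by $Z_\tau$ and representatives of the $w\in W$ with $w\alpha\in\alpha+Y$. By §2.1, all these centralize $\rho_\tau$. So the constant $\gamma(0)$ extends, and we may assume $\gamma(0)=1$.

Then $\gamma$ takes values in the big cell. Its torus component is $\mu_b$-invariant, so it extends. Its root components are sections of the $I_a$ away from the node. They extend because $I_a$ has depth two, by Lemma 2. ∎

## 4. Comparison with torsion-free sheaves

Put $\mathbf G=\prod GL(V_j)\subset\mathbf M=\prod\operatorname{End}(V_j)$. Choose finitely many $G$-invariant maps
$$\theta_a:V^{k_a}\times\mathfrak g\to\mathbb C,$$
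multilinear in $V$ and homogeneous of degree $l_a$ in $\mathfrak g$. By polarization, we can arrange that their values on columns of matrices generate $\mathbb C[\mathbf M\times\mathfrak g]^G$. We take those with $k_a=0$ to be the basic invariants of $\mathfrak g$. We also include
$$\theta_{\det}=\det(v_1,\dots,v_n),\qquad \theta_\phi=\det(\phi v_1,v_2,\dots,v_n).$$

Let $\mathcal T$ be the algebraic stack of the following data:

* flat families of torsion-free sheaves $E_j$, of rank $n_j$ on every component;
* maps $\theta_a:E^{\otimes k_a}\to L^{l_a}$, with $\theta_{\det}$ nonzero at every generic point of every fibre.

Define $\mathcal T_0$ likewise, using only the $a$ with $l_a=0$. Lemma 2 gives morphisms $\mathcal H\to\mathcal T$ and $\mathcal B\to\mathcal T_0$.

The open set $\det\ne0$ in $\mathbf M/\!/G$ is a single $\mathbf G$-orbit with stabilizer $G$. Thus the image of $P$ in $\mathcal T_0$ recovers $P|_{C^{sm}}$ functorially.

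**Proposition 5.** The morphism $\mathcal H\to\mathcal T$ is proper with finite diagonal, and $\mathcal N$ is ample on its fibres.

Ampleness on a Deligne–Mumford stack means that a power descends to an ample bundle on the coarse space.

*Proof.* The map $\phi\mapsto\theta_\phi$ is a fibrewise injective linear map of linear schemes over $\mathcal B$, hence a closed immersion. So $\mathcal H$ is closed in $\mathcal B\times_{\mathcal T_0}\mathcal T$. It suffices to treat $\mathcal B\to\mathcal T_0$.

**Step 1: finite type.** Stratify $\mathfrak E$ and pass to finitely many charts on which the nodes, branches and sets $J$ are constant. If $E$ ranges over a bounded family, so does $V(\widetilde P)$, and hence so does $\widetilde P$.

The bundle $P$ is recovered by gluing from the simplices $\tau$, the bundle $\widetilde P$, and formal trivializations of $\widetilde P$. By Lemma 3, its isomorphism class depends only on jets of fixed order of these trivializations. Such data form a stack of finite type. Cover it by finitely many affine schemes, lift the jets to formal trivializations, and glue. The resulting families contain all the $P$ in question.

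**Step 2: properness.** We use the refined valuative criterion [St, Tag 0CQM], first for the affine diagonal and then for the morphism. It allows us to test only traits whose generic point lies in the dense open substack $\mathcal B|_{S^\circ}$.

Let $(E,\theta)\in\mathcal T_0(R)$ come generically from a $G$-bundle on a smooth curve. On $C_R^{sm}$, the tensors lie in the closed subvariety $\mathbf M/\!/G$ of the tensor space. The section $\theta_{\det}$ is invertible in codimension one, hence everywhere on $C_R^{sm}$. So $(E,\theta)$ defines a $G$-bundle there.

Since $E$ has depth two at the nodes, it is the pushforward of its restriction to $C_R^{sm}$. Lemma 4 now gives existence and uniqueness. The diagonal is proper and affine, hence finite.

**Step 3: dimension of the fibres.** Let $\Phi$ be an irreducible component of a fibre over a $\mathbb C$-point, and let $P\in\Phi$ be general. At a node $e$, let $\tau_e$ be its type and $\Pi_e$ the smallest cell containing $\tau_e$. We claim that
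$$\dim\Phi\le\sum_e(\dim\Pi_e-\dim\tau_e).\tag{2}$$

The fibre of $\mathfrak E\to S$ has finitely many points, and the image of $P$ has automorphism group of dimension $\sum\dim\tau_e$. So it suffices to bound by $\sum\dim\Pi_e$ the dimension of the tangent space to the fibre of $\mathcal B\to\mathfrak E\times_S\mathcal T_0$.

A tangent vector is a deformation of $P$, trivialized on $C^{sm}$, such that the induced trivialization of the deformation of $E$ extends over the nodes. At each node, it is given by a meromorphic section $\xi$ of $\mathfrak g_P$, modulo regular sections, with $\xi E\subset E$.

Write $\xi=\xi_0+\sum\xi_a$ in the root decomposition. Since $[\mathfrak g,\mathfrak g]$ is a summand of $V$, bracketing with constants in $\mathfrak t\cap[\mathfrak g,\mathfrak g]$ gives $\xi_a\in I_a$. So we may assume $\xi=\xi_0$.

For each weight $\chi$ we have $\chi(\xi_0)\in\operatorname{End}(I_\chi)$. This ring is $\mathcal O$ if $\chi(\alpha)\in\mathbb Z$, and $\widetilde{\mathcal O}$ otherwise. Thus the class of $\xi_0$ lies in $\mathfrak t\otimes(\widetilde{\mathcal O}/\mathcal O)\cong\mathfrak t$ and is killed by all weights with $\chi(\alpha)\in\mathbb Z$. That subspace has dimension $\dim\Pi_e$, proving (2).

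**Step 4: ampleness.** Fix a node. Let $X_\Pi$ be the affine toric variety of the cone over $\Pi\times\{1\}$, for the lattice $Y\oplus\mathbb Z$. Let $\mathcal X\to X_\Pi$ be the smooth toric Deligne–Mumford stack given by $\Sigma|_\Pi$, with ray generators $N(v,1)$.

Write $(\gamma,s)$ for the coordinates on the torus $T\times\mathbb G_m$. Grouping the toric divisors by colour gives a map $\mathcal X\to[\mathbb A^{r+1}/H]$ over the $s$-line. By the choice of the $w_i$, the pullback of $\mathcal N$ is ample over $X_\Pi$.

On $xy=s$, glue the trivial bundles on $x\neq0$ and $y\ne0$ by $\gamma$. Locally on $\mathcal X$, $\gamma$ is a unit times $\prod t_i^{Nv_i}$. So this bundle extends locally as a standard bundle on the Cox curve. The extensions glue, because the total space is smooth and the omitted locus has codimension two.

The coefficients in (1) are functions on $X_\Pi$. Hence each $I_\chi$ is pulled back from the curve over $X_\Pi$, compatibly with the branch trivializations.

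Let $O_\tau\to O_\Pi$ be the map of torus orbits, and let $Z_e$ be the closure of a component of one of its fibres. Then $Z_e$ is proper of dimension $\dim\Pi_e-\dim\tau_e$, and the $I_\chi$ are constant along it.

Identify $P$ near each node with the member of this family at a point of $Z_e\cap O_{\tau_e}$. Glue these families to the constant bundle $P|_{C^{sm}}$. We get a map from $\prod Z_e$ to our fibre, whose image contains $P$.

The pullback of $\mathcal N$ is ample, so the map is finite on coarse spaces. By (2), its image is $\Phi$. Ampleness descends along finite surjections and can be checked on irreducible components. ∎

## 5. The moduli space

### 5.1. The quotient problem

Let $h$ be the fibre degree of $\mathcal O(1)$. On $\mathcal B$ we have $\chi(E_j(m))=n_jq_j$, where $q_j=mh+\mu_j+1-g$ and $\mu_j$ depends only on $d$. For large $m$, put
$$U_j=\mathbb C^{n_jq_j},\qquad U=\bigoplus U_j,\qquad \Gamma=\prod GL(U_j).$$

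Let $\mathcal Z$ parametrize points of $\mathcal T$ with $E(m)$ globally generated and $H^1(E(m))=0$, together with isomorphisms $U_j\cong H^0(E_j(m))$. It is open in a linear scheme over an open subset of a product of Quot schemes. So it is separated and of finite type over $S$. Put $\mathcal Q=\mathcal H\times_{\mathcal T}\mathcal Z$. Then $[\mathcal Q/\Gamma]$ is open in $\mathcal H$.

Let $\mathbb V$ be the affine $S$-scheme of tuples of linear maps
$$\theta_a:U^{\otimes k_a}\to H^0(L^{l_a}(k_am)).$$
The scalars in $\Gamma$ contract all components with $k_a>0$, so $\mathbb V/\!/\Gamma=A$.

The map $\mathcal Z\to\mathbb V$ is injective on geometric points. Indeed, $\theta_{\det}$ determines the kernel of $U\otimes\mathcal O\to E(m)$ at the generic points, and $E$ is torsion-free.

All filtrations $F_c$ below are increasing, indexed by real numbers, and compatible with the decomposition over $j$. Put $\operatorname{tr}F=\sum c\dim\operatorname{gr}_c$. Say that $\theta$ has *level $\ge b$* if
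$$\theta_a(F_{c_1},\dots,F_{c_{k_a}})=0\quad\text{whenever}\quad \sum c_i<k_ab .$$

Linearize $\mathbb V$ by the rational character $\prod\det_j^{1/q_j}$. By the Hilbert–Mumford criterion [Ki], $\theta$ is semistable if and only if
$$\nu(F):=\sum_j\operatorname{tr}(F|U_j)/q_j\ge0\tag{3}$$
for every filtration $F$ of $U$ for which $\theta$ has level $\geq0$. The quotient $\mathbb V^{ss}/\!/\Gamma$ is projective over $A$. Let $\mathcal Q^{ss}$ be the preimage of $\mathbb V^{ss}$.

We will use two observations repeatedly.

**(a)** Filter $V$ by the weights of a real cocharacter of $G$. If $\phi$ preserves this filtration, then the standard tensors have level $\ge0$. This follows from their $G$-invariance.

**(b)** At a point of $\mathcal Q^{ss}$, let $F$ be a filtration of $E$ by subsheaves for which $\theta$ has level $\ge0$. Then
$$\sum_j q_j^{-1}\sum_c c\,\chi(\operatorname{gr}_cE_j(m))\ge0 .\tag{4}$$
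To see this, apply (3) to the subspaces $H^0(F_cE(m))$ and use $h^0\ge\chi$.

### 5.2. Semistable limits are principal bundles

**Proposition 6.** For $m\gg0$, the map $\mathcal Q^{ss}\to\mathbb V^{ss}$ is proper, and $\mathcal N$ is relatively ample.

*Proof.* By Proposition 5 and §5.1, the map is separated and of finite type, and $\mathcal N$ is ample on its fibres. It remains to prove the existence part of the valuative criterion.

Let $R$ be a complete discrete valuation ring with algebraically closed residue field and fraction field $K$. Take a $K$-point of $\mathcal Q$ whose image extends to $\mathbb V^{ss}(R)$. Below, $\kappa$ denotes various constants independent of $m$, $R$ and the point.

Extend $E_K(m)$ to the sheaf on $C_R$ generated by $U\otimes R$. Remove the finitely many points where its special fibre has torsion, and push forward. This gives a coherent flat extension $E_R(m)$ with torsion-free special fibre $E_0(m)$.

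The tensors extend to $E_R$, because they are regular on $U$ and $\mathcal O_{C_R}$ has depth two at closed points. The space $U$ generates $E_0(m)$ generically.

Let $C_v$ be the normalized components of the special fibre, and $h_v$ their degrees.

**Step 1: an inequality.** Suppose that, for each $v$, we have a filtration $F_v$ of the generic fibre of $E_0$ on $C_v$, with nonnegative jumps, for which $\theta$ has level $\ge1$. Pull it back to $U$ for $c\ge0$, and set it equal to zero for $c<0$. Put
$$\sigma_v=\int_0^\infty\dim(U/F_{v,c}U)\,dc .$$

The intersection $F_c=\bigcap_vF_{v,c}U$ has trace at most $\sum\sigma_v$, and $\theta$ has level $\geq1$ for it. Shifting by $1$ and applying (3) gives $\nu(F)\ge n$. Therefore
$$\sum_v\sigma_v\ge n\min_j q_j\ge nmh-\kappa .\tag{5}$$

Now let $\mathcal V$ be a vector bundle on $C_v$ with the same generic fibre as $E_0$, such that $U$ maps into $H^0(\mathcal V(m))$. Extend $F_v$ by subbundles. A bundle generically generated by its sections has $h^0\le\deg+\operatorname{rk}$. Applying this to the quotients of $\mathcal V(m)$ gives
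$$\sigma_v\le(mh_v+1)\operatorname{tr}F_v+\sum_c c\deg\operatorname{gr}_c\mathcal V .\tag{6}$$

**Step 2: $\theta_{\det}$ is nonzero on every component.** Take $\mathcal V$ to be the pullback of $E_0$ modulo torsion. Replace the $\theta_a$ with $k_a>0$ by tensor powers having a common number $k$ of arguments. At the generic point of $C_v$, they form a vector $\theta'$ in a representation of $\mathbf G$. The torus characters of this representation, divided by $k$, lie in the simplex
$$\{\beta\in\mathbb R^n:\beta_i\ge0,\ \textstyle\sum\beta_i=1\}.$$

If $\theta'=0$, take $F_v$ concentrated in degree zero, so that $\sigma_v=0$.

Otherwise, apply the theory of the optimal flag ([Ke] and [RR, Proposition 1.12]). It gives a filtration over the function field with these properties:

* Its vector of jumps $\beta$ lies in a fixed finite subset of the simplex.
* The tensors have level $\geq|\beta|^2$.
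* Some polynomial $f$ of degree $b>0$ is nonzero on the associated graded tensor and transforms under the Levi subgroup by the character $bk\beta$.

We may take $f$ homogeneous in each tensor. Evaluating it gives a nonzero map
$$\bigotimes_c(\det\operatorname{gr}_c\mathcal V)^{bkc}\to L^{l},\qquad 0\le l\le\kappa b.$$
Hence $\sum c\deg\operatorname{gr}_c\mathcal V\le\kappa$. Let $F_v$ be this filtration with its jumps divided by $|\beta|^2$. Then (6) gives
$$\sigma_v\le mh_v/|\beta|^2+\kappa .$$

We have $|\beta|^2\ge1/n$, with equality only for $\beta=(1/n,\dots,1/n)$. There are finitely many possible $\beta$. So, for $m\gg0$, (5) forces $\theta'\ne0$ and $|\beta|^2=1/n$ on every component.

Thus $f$ is a semi-invariant of $\mathbf G$ with character $\det^{b'}$, where $b'>0$. Its pullback to $\mathbf M\times\mathfrak g$ is then $\det^{b'}\cdot f_0$, with $f_0\in\mathbb C[\mathfrak g]^G$.

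This identity holds for our tensors over $K$. Moreover $f_0(\phi)$ is regular on $C_R$, being a polynomial in the Hitchin coordinates. Since $f(\theta')\ne0$ on $C_v$, so is $\theta_{\det}$.

Therefore $(E_R,\theta)\in\mathcal T(R)$. By Proposition 5, after extending $R$, it comes from some $(P,\phi)\in\mathcal H(R)$ extending the given Higgs bundle.

**Step 3: bounds independent of $m$.** Form $\widetilde P$ for the special fibre, as in §3. Let $D_v\subset C_v$ be a sufficiently large fixed multiple of the preimage of the nodes. Then $\mathcal V=V(\widetilde P)(D_v)$ can be used in (6), and $\phi$ is a section of $\operatorname{ad}\widetilde P\otimes L(D_v)$.

Let $\mu\in Y_{\mathbb Q}$ be the dominant Harder–Narasimhan type of $\widetilde P$ on $C_v$. Enlarge the canonical reduction to the parabolic $Q$ whose Levi has the simple roots $a$ with
$$a(\mu)\le\max(0,\deg L(D_v)).$$
All Harder–Narasimhan slopes of the bundle with fibre $\mathfrak g/\mathfrak q$, twisted by $L(D_v)$, are negative. So $\phi$ preserves the $Q$-reduction.

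Use the norm $|\mu|^2=\sum_\chi\chi(\mu)^2$. Let $\mu'$ be the orthogonal projection of $\mu$ to the centre of the Levi. It is dominant, and $|\mu-\mu'|\le\kappa$.

Define $F_v$ by placing the $\chi$-weight space in degree $1-\chi(\mu')/|\mu'|$, or in degree $1$ if $\mu'=0$. The jumps are nonnegative. The trace is $n$, since $\det V$ is trivial. By (a), the level is $\geq1$. Since $(\mu,\mu')=|\mu'|^2$, inequality (6) gives
$$\sigma_v\le nmh_v+\kappa-|\mu'| .$$
Summing over $v$ and using (5), we get $|\mu|\le\kappa$ on every component.

So $E_0$ contains, with finite colength, the pushforward of a bundle on the normalization whose slopes are at least $-\kappa$. For uniformly large $m$, this gives $H^1(E_0(m-1))=0$. Hence $E_0(m)$ is globally generated and has no $H^1$.

Finally, $U\to H^0(E_0(m))$ is injective. Otherwise, placing its kernel in degree $-1$ and the quotient in degree $0$ would violate (3). By dimension, the map is bijective. We have obtained the required point of $\mathcal Q^{ss}(R)$. ∎

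### 5.3. Smooth curves

**Lemma 7.** For $m\gg0$, the stack $[\mathcal Q^{ss}/\Gamma]|_{S^\circ}$ is the stack of semistable Higgs bundles of type $d$.

*Proof.* Suppose that $(P,\phi)$ is unstable. It has a $\phi$-invariant reduction to a maximal parabolic, whose degree vector is a central vector plus $b\lambda$. Here $b>0$ and $\lambda$ is the corresponding fundamental coweight of the derived group.

Filter $E$ by the weights of $-\lambda$. Since $\lambda$ has trace zero on each $V_j$, the left side of (4) is $-b\sum_j\operatorname{tr}_{V_j}(\lambda^2)/q_j<0$. So $(P,\phi)$ does not occur in $\mathcal Q^{ss}$.

Conversely, let $(P,\phi)$ be semistable. Then each $(E_j,\phi)$ is semistable, by the proof of [RR, Theorem 3.18]. In that proof, a destabilizing subbundle gives an unstable generic point of a Grassmann bundle, whose Kempf parabolic destabilizes $P$. If the subbundle is $\phi$-invariant, then $\phi$ lies in the Lie algebra of its stabilizer, hence of that parabolic.

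It follows that the Harder–Narasimhan slopes of the $E_j$ are uniformly bounded [Ni]. So $(P,\phi)$ occurs in $\mathcal Q$ for $m\gg0$.

For a subbundle $E'\subset E_j$, put $\epsilon(E')=\deg E'-\mu_j\operatorname{rk}E'$, so that $\epsilon(E')\le\kappa$. For uniformly large $m$,
$$h^0(E'(m))\le q_j\operatorname{rk}E'+\max(0,\epsilon(E')).\tag{7}$$
Indeed, fix a sufficiently negative constant. If the least slope of $E'$ exceeds it, then $H^1(E'(m))=0$ and (7) follows from Riemann–Roch. Otherwise, apply $h^0\le\operatorname{rk}\cdot\max(0,\text{slope}+1)$ to the Harder–Narasimhan factors of $E'(m)$. This gives $h^0(E'(m))\le q_j\operatorname{rk}E'$.

Now let $F$ be a filtration of $U$ for which $\theta$ has level $\ge0$. Let $F_cE$ be the subbundles it generates generically, and let $t$ be the trace of this filtration on the generic fibre. The tensor $\theta_{\det}$ gives $t\ge0$. Evaluating $\theta_\phi$ on an adapted basis gives
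$$\phi(F_cE)\subset F_{c+t}E\otimes L .$$

So $F_cE_j$ is $\phi$-invariant outside a set of $c$ of measure at most $n_jt$. Where it is invariant, $\epsilon(F_cE_j)\le0$. By (7),
$$\nu(F)=t+\sum_j\int\Big(\operatorname{rk}F_cE_j-\frac{\dim F_cU_j}{q_j}\Big)dc\ \ge\ t-\sum_j\frac{\kappa n_jt}{q_j}.$$
This is nonnegative for $m\gg0$. ∎

### 5.4. Proof of (1), (2) and (5)

By Proposition 6, the coarse space $\overline Q$ of $\mathcal Q^{ss}$ is projective over $\mathbb V^{ss}$. A power of $\mathcal N$ gives a $\Gamma$-linearized relatively ample bundle on it. Also, $\mathbb V^{ss}$ is affine over $\mathbb V^{ss}/\!/\Gamma$.

Apply geometric invariant theory to $\overline Q$ and this bundle, relative to $\mathbb V^{ss}/\!/\Gamma$. The semistable locus has a good quotient $M$, projective over $\mathbb V^{ss}/\!/\Gamma$ and hence over $A$.

Let $\mathcal Q'\subset\mathcal Q^{ss}$ be the preimage of this locus, and define
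$$\mathcal M=[\mathcal Q'/\Gamma].$$
This is open in $\mathcal H$ and has good moduli space $M$, which proves (2).

Over $S^\circ$, the bundle $\mathcal N$ has a nowhere vanishing invariant section. So $\mathcal Q'=\mathcal Q^{ss}$ there, and Lemma 7 gives (1).

The locus $\phi=0$ in $\mathcal M$ is open in $\mathcal B$, hence smooth over $\mathfrak E$. Its good moduli space is closed in $M$ and lies over the zero section of $A$, so it is projective over $S$. Flatness passes to good moduli spaces [Al, Theorem 4.16]. This proves (5). ∎

## 6. Smoothness: proof of (3)

We show that $\mathcal M\to\mathfrak E$ is smooth. The obstructions at $(P,\phi)$ lie in the cokernel of
$$\operatorname{ad}\phi:H^1(\mathfrak g_P)\to H^1(\mathfrak g_P\otimes L).$$
Put $L'=L\otimes\omega^{-1}$. By Lemma 2 and Serre duality, the dual of this cokernel consists of the $\psi\in H^0(\mathfrak g_P\otimes L'^{-1})$ with $[\phi,\psi]=0$. We must show that $\psi=0$.

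Negative powers of $L'$ have no sections, so $\psi$ is nilpotent at every generic point. Let $F$ be its Jacobson–Morozov filtration there, with $\psi F_k\subset F_{k-2}$. Extend it to $E$ by saturated subsheaves. Since $\phi$ commutes with $\psi$, it preserves $F$. By (a), inequality (4) applies.

For $k>0$, the map
$$\psi^k:\operatorname{gr}_kE_j\otimes L'^k\to\operatorname{gr}_{-k}E_j\tag{8}$$
is a generic isomorphism of torsion-free sheaves, hence injective. Since $L'$ has nonnegative degree on every component,
$$\chi(\operatorname{gr}_kE_j(m))\le\chi(\operatorname{gr}_{-k}E_j(m)).$$
Inequality (4) forces equality throughout. Thus all the maps (8) are isomorphisms, and $\psi$ vanishes on every component where $L'$ has positive degree.

Suppose that $\psi\ne0$. By connectedness, there is a node at which $\psi$ vanishes identically on exactly one branch. Trivialize $L'$ near it.

Apply (8), with $k=2$, to the summand of $E$ coming from $[\mathfrak g,\mathfrak g]$. We obtain a local section $\xi\in F_2$ with
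$$[\psi,[\psi,\xi]]\equiv-2\psi\pmod{F_{-3}}.$$
Put $\zeta=[\xi,\psi]$. On one branch $\zeta=0$. On the other, $\zeta$ agrees generically, modulo $F_{-1}$, with the semisimple element of an $\mathfrak{sl}_2$-triple for $\psi$.

So the regular function $\operatorname{tr}_V(\zeta^2)$ is zero on one branch and a positive integer on the other. This is impossible. Hence $\psi=0$, and (3) follows from the description of $\mathfrak E$. ∎

*Proof of the Corollary.* The map $\mathfrak E\to S$ factors through the $N$-th root stack of $s=0$. Pull $\mathcal M$ back along its étale chart $s=s'^N$. The result is regular, with local equation $s'=t_0\cdots t_r$. It is finite over $\mathcal M$, so it has a good moduli space finite over $M$. ∎

## 7. Flatness of the Hitchin map: proof of (4)

Let $L=\omega(D)$, and let $B$ now denote a Borel subgroup containing $T$. Put
$$\delta=(g-1)\dim G+\deg D\cdot\dim G/B .$$

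**Lemma 8.** On a fixed Cox curve, the nilpotent locus in $\mathcal H$ has dimension at most $\delta$.

*Proof.* Let $\mathcal B'$ be the stack of bundles in $\mathcal B$ on this curve, with Borel reductions at the points of $D$. It is smooth of dimension $\delta$. Let $\mathfrak g'_P\subset\mathfrak g_P$ be the subsheaf preserving these reductions.

By Lemma 2, $H^1(\mathfrak g'_P)^*$ is the space of Higgs fields with residues in the corresponding nilradicals. Every nilpotent Higgs field arises in this way. It therefore suffices to show that the Liouville form vanishes on the nilpotent locus in $T^*\mathcal B'$, pulled back to a smooth chart of $\mathcal B'$. That locus is then isotropic, which gives the bound.

Let $\Bbbk$ be the algebraic closure of the function field of one of its components, and let $\partial$ be a derivation of $\Bbbk/\mathbb C$. The Liouville form takes the value $\langle\xi,\phi\rangle$ on $\partial$. Here $\xi\in H^1(\mathfrak g'_P)$ is the class of the torsor of local lifts of $\partial$ to $P$ that preserve the reductions at $D$.

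At each generic point of the curve, choose a Borel reduction whose nilradical contains $\phi$. Let $\mathfrak b_P\subset\mathfrak g_P'$ be the subsheaf preserving these generic reductions. It pairs to zero with $\phi$.

We claim that, formally at every point, the bundle with all its reductions is isomorphic to one defined over $\mathbb C$. At an unmarked smooth point this is clear. At a marked point it follows from the Iwasawa decomposition: every Iwahori orbit on $(G/B)(\Bbbk((x)))$ contains a point $wB$.

At a node, use Lemma 3. By the Iwasawa decomposition, the two pro-unipotent radicals move the pair of reductions to $(z\,wB,\ z'w'B)$, with $z,z'\in Z_\tau$ acting through the Levi factors. The stabilizers of $wB$ and $w'B$ in $Z_\tau$ are Borel subgroups containing $T$. By the Bruhat decomposition, the diagonal $Z_\tau$ then moves the pair to one of the form $(wB,w''B)$. This proves the claim.

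Thus $\partial$ has formal local lifts preserving all reductions. By faithful flatness of completion, it has Zariski local ones. So $\xi$ comes from $H^1(\mathfrak b_P)$, and $\langle\xi,\phi\rangle=0$. ∎

Scaling $\phi$ to zero and using upper semicontinuity, we see that all fibres of $\mathcal H\to\mathfrak E\times_SA$ have dimension at most $\delta$.

Put $z=\dim Z(G)$ if $D=0$, and $z=0$ otherwise. By stability of $(C,D)$ and Riemann–Roch, $A$ is a vector bundle over $S$ of rank
$$\dim G\cdot\deg L+z-\delta.$$

Locally on $\mathcal B$, represent the cohomology of $\mathfrak g_P\otimes L$ by a two-term complex of vector bundles. If $D=0$, first split off the central summand, whose sections form a vector bundle. This presents $\mathcal H$ as a zero locus in a smooth stack, with expected dimension
$$\dim S+\dim G\cdot\deg L+z=\dim(\mathfrak E\times_SA)+\delta .$$

By the fibre bound, this is its actual dimension. So $\mathcal H$ is a local complete intersection, and by miracle flatness it is flat over the smooth stack $\mathfrak E\times_SA$. Since $\mathfrak E\to S$ is flat, $\mathcal M$ is flat over $A$. So is its good moduli space $M$. This proves (4) and completes the proof of the Theorem. ∎
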